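\documentclass[]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\interior}{int}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}

\title{A conformal dimension gap for boundaries of hyperbolic groups}
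\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the conformal dimension of the boundary of a hyperbolic group equals its topological dimension $n\ge2$. We show that the group acts geometrically on $\HH^{n+1}$, or has a quasiconvex subgroup of infinite index with $n$-dimensional boundary. The conformal dimension is not assumed to be attained. In particular, Pontryagin sphere boundaries have conformal dimension greater than $2$.
\end{abstract}

\section{Introduction}

Beeker and Lazarovich \cite{BL} found three possible boundaries for a one-ended hyperbolic group that is cubulated by surface subgroups with virtually cyclic intersections: $\Sph^2$, the Pontryagin sphere and the Pontryagin surface $\Pi(2)$. In the first case the group acts geometrically on $\HH^3$, by Markovic \cite{Mar}. All three spaces have topological dimension $2$, and one may ask whether the other two can be as thin as the round sphere in the metric sense as well.

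The relevant invariant is the (Ahlfors regular) \emph{conformal dimension} $\Confdim\partial G$. It is the infimum of the dimensions of the Ahlfors regular metrics on $\partial G$ that are quasisymmetric to a visual metric, and it is at least $\dim\partial G$. By Eriksson-Bique \cite{EB}, the infimum of the Hausdorff dimensions is the same if Ahlfors regularity is not required.

Bonk and Kleiner \cite{BK} proved that if $\Confdim\partial G=\dim\partial G=n\ge2$ \emph{and the infimum is attained}, then $G$ acts geometrically on $\HH^{n+1}$. The infimum is often not attained \cite{BP,BoK2}, so their theorem gives no strict inequality. For $n=1$, Mackay \cite{Mac} proved the strict inequality for connected boundaries without local cut points, and Carrasco and Mackay \cite{CM} analysed the case of equality. Here we remove the attainment hypothesis in all dimensions $n\ge2$.

\begin{theorem}\label{main thm}
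Let $G$ be a hyperbolic group with $\dim\partial G=n\ge2$. Assume that every quasiconvex subgroup of infinite index has a boundary of dimension less than $n$. Then either $\Confdim\partial G>n$, or $G$ acts geometrically on $\HH^{n+1}$.
\end{theorem}

Some assumption on subgroups is needed: the free product of two cocompact lattices of $\HH^{n+1}$ has a boundary of conformal dimension $n$ (see \cite{CM}). The assumption is automatic for surface-like boundaries and for their analogues in higher dimension, such as the trees of manifolds of \cite{Sw}.

\begin{corollary}\label{main cor}
The conclusion of Theorem \ref{main thm} holds whenever $\dim\partial G=n\ge2$ and $\check H^n(\partial G;\ZZ)$ is a finitely generated abelian group. In particular:
\begin{enumerate}
\item If $\partial G$ is the Pontryagin sphere or $\Pi(2)$, then $\Confdim\partial G>2$. If $\partial G$ is a tree of $n$-manifolds other than $\Sph^n$, then $\Confdim\partial G>n$.
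\item If $G=\pi_1M$ for a closed aspherical $(n+1)$-manifold $M$, then $\Confdim\partial G=n$ if and only if $M$ is homotopy equivalent to a closed real hyperbolic manifold.
\end{enumerate}
\end{corollary}

Cashen, Dani, Schreve and Stark \cite{CDSS} showed that Pontryagin sphere boundaries can have arbitrarily large conformal dimension, and asked whether the value $2$ occurs. The first item shows that it does not. The second item applies, for example, to the Gromov--Thurston manifolds \cite{GT}. A proof of Cannon's Conjecture has been announced in \cite{OAI}. It covers the case $\partial G\cong\Sph^2$, and we do not use it.

A geometric action on a CAT($-1$) space gives an Ahlfors regular visual metric whose dimension is the critical exponent \cite{Bou,Coo}. Thus, if $G$ is as in Theorem \ref{main thm} and does not act geometrically on $\HH^{n+1}$, there is $\epsilon(G)>0$ such that all its geometric actions on CAT($-1$) spaces have critical exponent at least $n+\epsilon(G)$.

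The proof does not try to extract a limit from metrics of almost minimal dimension. We look instead for the two continua that are \emph{cheapest} to separate by a function of small discrete $n$-energy. If $\Confdim\partial G=n$, the corresponding functions converge to a single non-constant function. Its translates under $G$ provide a map to $\RR^n$ whose image has positive measure, and a blow-up of this map is a quasisymmetric homeomorphism on an open set.

Several ingredients come from earlier work. The discrete energies are a form of the combinatorial modulus of \cite{BoK1}; for limits of normalized discrete energies see also \cite{Kig}. Equicontinuity comes from Lebesgue's classical argument for monotone functions. The last step adapts the stable point argument of \cite{BK} and the passage from modulus estimates to quasisymmetry in \cite{HK}. We also need an auxiliary statement on invariant decompositions of $\partial G$ into continua, Proposition \ref{prop: fibres}. For Coxeter groups such decompositions were described by Bourdon and Kleiner \cite{BoK1}; we include a proof of what we need in general.

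When the assumption of Theorem \ref{main thm} fails, one can pass to a subgroup and try again. We do not know that this process stops.

\begin{question}
If $\Confdim\partial G=\dim\partial G=n\ge2$, does $G$ contain a quasiconvex subgroup that acts geometrically on $\HH^{n+1}$?
\end{question}

\section{A cabinet of tools}

Throughout, $G$ and $n$ are as in Theorem \ref{main thm}, and $\Xi=\partial G$. We fix a Cayley graph of $G$ and a visual metric $d\asymp a^{-(\cdot|\cdot)}$ on $\Xi$ of diameter $1$. It is Ahlfors $Q$-regular for some $Q$ \cite{Coo}, and each element of $G$ is bi-Lipschitz. Balls are open, and $\osc(u,E)=\diam u(E)$. The letter $C$ denotes constants that may change from line to line; subscripts indicate dependence on a varying parameter.

\subsection{Connectivity}

We use two results of Bestvina and Mess \cite{BM}. For a hyperbolic group $H$, the reduced group $\check H^k(\partial H;\ZZ)$ is isomorphic to $H^{k+1}(H;\ZZ H)$, and $\dim\partial H$ is the largest $k$ for which it is non-zero.

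\begin{lemma}\label{lem: connectivity}
The space $\Xi$ is connected and has no local cut points. There is $L\ge1$ such that:
\begin{enumerate}
\item any $z,z'\in\Xi$ lie in a continuum of diameter at most $Ld(z,z')$;
\item any two points at distance $r$ from a point $x$ lie in a continuum contained in $\Ann(x,r/L,Lr)=\{z: r/L\le d(x,z)\le Lr\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Xi$ is disconnected or has a local cut point, then $G$ splits over a finite or two-ended subgroup $E$, by the theorems of Stallings and Bowditch \cite{Bow}. The vertex groups are quasiconvex and of infinite index, so they satisfy $H^{n+1}(G_v;\ZZ G)=0$. Also $H^n(E;\ZZ G)=0$, since $n\ge2$. The Mayer--Vietoris sequence gives $H^{n+1}(G;\ZZ G)=0$, a contradiction. For connected boundaries without local cut points, (1) is proved in \cite{BK2} and (2) in \cite{Mac}.
\end{proof}

\subsection{The microscope}

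Put $N=nQ+1$. For a ball $B=B(x,r)$ and a finite measure $\mu$ on $\Xi$, set
\[
w_B(z)=\bigl(1+d(x,z)/r\bigr)^{-N},\qquad \mu[B]=\int w_B\,d\mu .
\]
If $B'$ has its centre in $B(x,Rr)$ and radius at most $Rr$, then $w_{B'}\le C_Rw_B$.

A \emph{zoom} for $B$ is an element $g\in G$ such that $g^{-1}$ lies on a geodesic ray from $1$ to $x$, at distance $\lfloor\log_a(1/r)\rfloor$ from $1$. Changing the base point in the Gromov product gives
\begin{equation}\label{eq: zoom}
d(gz,gz')\asymp\frac{r\,d(z,z')}{(r+d(x,z))(r+d(x,z'))}.
\end{equation}
So on $B(x,Rr)$ the zoom multiplies distances by $1/r$, up to a factor $C_R$. For $z\in B(x,Rr)$, $\rho\le1$ and any $z'\in\Xi$, \eqref{eq: zoom} also gives
\begin{equation}\label{eq: weights}
w_{B(z,\rho r)}(z')\le C_R\,w_B(z')\,w_{B(gz,\rho)}(gz').
\end{equation}

\begin{definition}
A continuous function is \emph{$r$-monotone} if, for every non-empty open set $W$ of diameter at most $r$ whose closure lies in its domain, its maximum and minimum over $\overline W$ are attained on $\partial W$.

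A finite measure $\mu$ on $\Xi$ \emph{controls} a continuous function $f$ on an open set $\Omega$ if for every compact $K\subseteq\Omega$ there are $r_K,C_K>0$ such that $f$ is $r_K$-monotone on $\interior K$ and $\osc(f,B)^n\le C_K\mu[B]$ for all balls $B\subseteq K$ of radius at most $r_K$.
\end{definition}

A \emph{translate} $f\circ g$ of a controlled function is controlled.

\begin{lemma}[Compactness]\label{lem: compactness}
Let $B_i=B(x_i,r_i)$ be balls with zooms $g_i$, and let $R_i\to\infty$. Let $u_i$ be $(r_i/2)$-monotone functions on $B(x_i,R_ir_i)$ with $|u_i(x_i)|\le1$. Let $\mu_i$ be measures with $\sup_i\mu_i[B_i]<\infty$ such that
\[
\osc(u_i,B)^n\le\mu_i[B]
\]
for all balls $B\subseteq B(x_i,R_ir_i)$ of radius between $r_i/R_i$ and $r_i/4$.

After passing to a subsequence, $u_i\circ g_i^{-1}$ converges locally uniformly to a function $f$ on a set $\Omega$, which is $\Xi$ or the complement of a point. For each $R$ the sets $g_iB(x_i,Rr_i)$ eventually lie in a fixed compact subset of $\Omega$. The function $f$ is controlled by a weak limit of the measures $(g_i)_*(w_{B_i}\mu_i)$.
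\end{lemma}

\begin{proof}
If $r_i\not\to0$, we may assume that $g_i$ is constant, and we take $\Omega=\Xi$. Otherwise choose $z_i$ with $d(x_i,z_i)\ge1/2$, assume that $g_iz_i\to p$, and take $\Omega=\Xi-\{p\}$. By \eqref{eq: zoom}, the sets $g_iB(x_i,Rr_i)$ stay away from $p$, and each compact subset of $\Omega$ eventually lies in them for some $R$.

Fix $R$, a small $\epsilon>0$ and an integer $J$. Let $x\in B(x_i,Rr_i)$ and $\rho_j=(8L^2)^{-j}r_i$. The annuli $\Ann(x,\rho_j/2L,2L\rho_j)$, $1\le j\le J$, are disjoint, so one of them has $\mu_i$-measure at most $C_R/J$. By monotonicity and Lemma \ref{lem: connectivity}(2), the oscillation of $u_i$ on $B(x,\rho_j)$ is at most its oscillation on a continuum in $\Ann(x,\rho_j/L,L\rho_j)$. Cover this continuum by at most $C\epsilon^{-Q}$ balls $B$ of radius $\epsilon\rho_j$ centred on it. Outside the chosen annulus, $w_B\le C_R\epsilon^Nw_{B_i}$. Hence for large $i$,
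\[
\osc(u_i,B(x,\rho_J))^n\le C_R\,\epsilon^{-nQ}\,(1/J+\epsilon^N).
\]
As $N>nQ$, this is as small as we like if we first choose $\epsilon$ and then $J$. So the functions $u_i\circ g_i^{-1}$ are equicontinuous on compact subsets of $\Omega$. They are locally bounded by Lemma \ref{lem: connectivity}(1), so a subsequence converges. Monotonicity passes to uniform limits, and the oscillation bound for $f$ follows from \eqref{eq: weights}.
\end{proof}

If $\Omega=\Xi-\{p\}$, we call $p$ the \emph{pole} of $f$.

\subsection{Energy and the weakest link}

For each dyadic number $s=2^{-j}$ fix a maximal $s$-separated set $N_s\subseteq\Xi$. The \emph{energy} of a continuous function $u:\Xi\to\RR$ at scale $s$ is the measure
\[
e_s(u)=\sum_{z\in N_s}\osc(u,B(z,s))^n\,\delta_z .
\]
By Lemma \ref{lem: connectivity}(1), for all $z\in\Xi$,
\begin{equation}\label{eq: chain}
\osc(u,B(z,Rs))^n\le C_R\,e_s(u)\bigl(B(z,C_Rs)\bigr).
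\end{equation}

\begin{definition}
For $k\ge0$, let $\kappa(k)$ be the infimum of $e_s(u)[B]$ over the following data: a ball $B=B(x,r)$ of dyadic radius, $s=2^{-k}r$, continua $A,A'$ of diameter at least $r$ within distance $2r$ of $x$, and a continuous function $u$ with $u\ge1$ on $A$ and $u\le0$ on $A'$.
\end{definition}

By \eqref{eq: chain}, $\kappa(k)>0$. The next lemma is the only place where the conformal dimension enters.

\begin{lemma}\label{lem: levels}
If $\Confdim\Xi=n$, there is a sequence $k_i\to\infty$ such that $\limsup_i\kappa(k_i)/\kappa(k_i-j)\le1$ for every $j\ge0$.
\end{lemma}

\begin{proof}
Let $d'$ be an Ahlfors $Q'$-regular metric quasisymmetric to $d$. Fix a ball and two disjoint continua as in the definition, for instance two subarcs of an arc, and take $u$ to be $d'$-Lipschitz. Each $B(z,s)$, $z\in N_s$, contains a $d'$-ball of radius comparable to its $d'$-diameter, and these sets have bounded overlap. Hence $\sum_z\osc(u,B(z,s))^{Q'}$ is bounded independently of $s$. By H\"older's inequality, $\kappa(k)=O(2^{kQ(1-n/Q')})$.

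Since $Q'$ can be arbitrarily close to $n$, we get $2^{-k/i}\kappa(k)\to0$ for each $i\ge1$. Choose $k_i\ge i$ at which this positive sequence is smaller than at all earlier indices. Then $\kappa(k_i)\le2^{j/i}\kappa(k_i-j)$ for $0\le j\le k_i$.
\end{proof}

\begin{lemma}[Straightening]\label{lem: straight}
Let $A,A'$ be continua of diameter at least $r$, and let $u$ be continuous with $u\ge1$ on $A$ and $u\le0$ on $A'$. There is an $(r/2)$-monotone $v:\Xi\to[0,1]$, equal to $1$ on $A$ and to $0$ on $A'$, such that for every ball $B$ of dyadic radius $\rho$ and $s=2^{-k}\rho$:
\begin{enumerate}
\item $e_s(v)[B]\le C\,e_s(u)[B]$;
\item $\kappa(k)\osc(v,B)^n\le e_s(v)[B]$ if $\rho\le r/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Truncate $u$ to $[0,1]$. Let $u^*(x)$ be the maximum of $\min_Eu$ over the continua $E\supseteq A\cup\{x\}$. Let $v(x)$ be the minimum of $\max_Eu^*$ over the continua $E\supseteq A'\cup\{x\}$. Neither operation increases the oscillation on any continuum or changes the values on $A\cup A'$. So $v$ is continuous, and (1) follows from Lemma \ref{lem: connectivity}(1) and \eqref{eq: chain}.

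By construction the sets $\{u^*\ge t\}$ and $\{v\le t\}$ are connected. For $0<t\le1$, the set $\{v\ge t\}$ is the union of $\{u^*\ge t\}$ with the components of $\{u^*<t\}$ that miss $A'$, so it is connected too. Thus, for every $z$, both $\{v\ge v(z)\}$ and $\{v\le v(z)\}$ are continua of diameter at least $r$. This gives monotonicity. Each of them has a subcontinuum of diameter at least $\rho$ within distance $\rho$ of $z$. Apply this to points where $v$ is largest and smallest on $\overline B$. Then (2) is the definition of $\kappa(k)$.
\end{proof}

\subsection{Trees in hulls}

This subsection is independent of the previous ones.

\begin{proposition}\label{prop: fibres}
Let $\pi:\Xi\to Y$ be a continuous equivariant map onto a compact metrizable $G$-space, with connected fibres $K_y=\pi^{-1}(y)$. For every $\delta>0$, only finitely many fibres have diameter at least $\delta$.
\end{proposition}

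Fix $\delta$. Let $\hull(y)$ be the set of elements of $G$ within distance $\Delta$ of a geodesic line with both ends in $K_y$, where $\Delta$ is chosen below. For fixed $g$, the condition $g\in\hull(y)$ is closed in $y$. The hull accumulates only on $K_y$, so $\hull(y)\cap\hull(y')$ is finite for $y\ne y'$. If it is not empty, we call its circumcentres the \emph{centres} of $(y,y')$. They form a set of uniformly bounded diameter, which depends equivariantly on the pair.

\begin{definition}
Let $\Phi\subseteq G$ be finite and symmetric. A \emph{tree} consists of a point $y\in Y$ and elements $g_v\in\hull(y)$, indexed by the finite binary words $v$, such that
\begin{itemize}
\item $g_\emptyset=1$, and $g_v^{-1}g_{v0},\,g_v^{-1}g_{v1}\in\Phi$;
\item the distance from $g_v$ to $g_{vw}$ is at least the length $|w|$;
\item distinct words of the same length give distinct elements.
\end{itemize}
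The \emph{state} of the vertex $v$ is $y_v=g_v^{-1}y$.
\end{definition}

For suitable $\Delta$ and $\Phi$, every $y$ with $\diam K_y\ge\delta$ is the root state of a tree. Indeed, fix an integer $M$ that is large in terms of $\delta$. Since $K_y$ is connected, there are points $\xi_v\in K_y$ with $\xi_{v0}=\xi_v$ and $d(\xi_{v1},\xi_v)=\frac\delta2a^{-M|v|}$. Take $g_v$ at distance $M|v|$ along a ray from $1$ to $\xi_v$.

Trees form a compact space, and the subtree at $v$, translated by $g_v^{-1}$, is again a tree. Branches $(g_s)$ are uniform quasigeodesics. Hyperbolicity therefore gives the following.
\begin{itemize}
\item[($*$)] Let $g_{s_0}$ be a point of such a quasigeodesic that is nearest to a centre of $(y,y')$. If $s+T\le s_0$, then $g_s^{-1}g_{s+T}$ lies in a set of at most $CT$ elements determined by $(g_s^{-1}y,g_s^{-1}y')$. If $s-T\ge s_0$, the same holds for $g_s^{-1}g_{s-T}$.
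\end{itemize}
The reason is that $g_{s\pm T}$ is then close to a geodesic from $g_s$ to the centre.

We write $H$ and $I$ for entropy and mutual information, with logarithms to base $2$. A \emph{stationary path} is a random quasigeodesic $(g_s)_{s\in\ZZ}$ with $g_0=1$, lying in the hull of a random point $y_0$, whose increments $a_s=g_{s-1}^{-1}g_s$ form a stationary process with finitely many values. Put $y_s=g_s^{-1}y_0$. Both ends of the path lie in $K_{y_0}$, so $y_0$ is a function of $(a_s)_{s\le0}$, and $y_T$ is a function of $(a_s)_{s>T}$. Given either of these, the entropy of $(a_1,\dots,a_T)$ is $T$ times the entropy rate. Hence
\begin{equation}\label{eq: information}
I(y_0;a_1,\dots,a_T)=o(T),\qquad I(y_T;a_1,\dots,a_T)=o(T).
\end{equation}

Let $Y_\infty$ be the set of $y$ with non-empty hull and infinite stabilizer. It is countable, since each such $K_y$ contains a fixed point of a loxodromic element.

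\begin{lemma}\label{lem: atoms}
If a stationary path satisfies $\PP(g_T=g)\le D2^{-T}$ for some $D$ and all $g$ and $T\ge1$, then $y_0\in Y_\infty$ almost surely.
\end{lemma}

\begin{proof}
Let $w=(a_1,\dots,a_{2T})$. Take a second copy of the path, with states $y'_s$, which has the same $w$ and is conditionally independent given $w$. Then
\[
I(y_0,y_0';w)\le I(y_0;w)+I(y'_0;w)=o(T),
\]
and likewise $I(y_{2T},y'_{2T};w)=o(T)$.

Suppose that $y_0\ne y_0'$. By ($*$), either $g_T$ lies in a set of $CT$ elements determined by $(y_0,y_0')$, or $g_{2T}^{-1}g_T$ lies in such a set determined by $(y_{2T},y'_{2T})$. If the pair were independent of $w$, each of these events would have probability at most $q=CDT2^{-T}$. By the data processing inequality, its true probability is at most $(o(T)+1)/\log(1/q)$, which tends to $0$.

So $\PP(y_0=y_0')\to1$. Since $w$ takes finitely many values, $y_0=y_0'$ almost surely implies that $y_0$ is an atom of its law. Hence this law is purely atomic. By Poincar\'e recurrence, every atom is fixed by infinitely many $g_s$.
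\end{proof}

A \emph{$D$-walk of length $t$} is a random tree with a random branch $g_0,\dots,g_t$, such that, given the tree, each branch has probability at most $D2^{-t}$. If $c(y)\subseteq G$ is a set of at most $m$ elements depending measurably on $y$, then
\begin{equation}\label{eq: forward}
\PP\bigl(g_s^{-1}g_{s+T}\in c(y_s)\bigr)\le Dm2^{-T}.
\end{equation}

\begin{lemma}\label{lem: memory}
For every $D$ there are a finite set $S\subseteq Y$ and a number $t_0$ such that every $D$-walk of length $t\ge t_0$ whose states avoid $S$ satisfies $H(g_t\,|\,y_t)\le t/2$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples of lengths $t_k\to\infty$ that avoid finite sets $S_k$ increasing to $Y_\infty$. View each walk from a uniformly random time. A subsequence converges in law to a stationary path, which satisfies the hypothesis of Lemma \ref{lem: atoms} by \eqref{eq: forward}.

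Choose $\eta>0$ with $4\eta\log|\Phi|<1/8$. With $C$ as in ($*$), choose $T$ with $CDT2^{-T}<\eta$ and $\log(2CT)<T/8$, and an integer $\ell>3T/\eta$. Let $S'\subseteq Y_\infty$ be a finite set of atoms of the limit, of total mass greater than $1-\eta$. Choose disjoint neighbourhoods $U_z$ of the points $z\in S'$ so small that $gU_z\cap U_{z'}\ne\emptyset$ implies $gz=z'$ for all products $g$ of at most $\ell$ elements of $\Phi$.

Fix a large $k$. Call a time $s$ \emph{close} if $y_s\in U_z$ for some $z=z_s$. Note that $z_s$ is a function of $y_s$, and that $z_s\ne y_s$ because $S'\subseteq S_k$. Cut $[0,t_k]$ into blocks of length $\ell$. All close times in a block give the same point $\tilde z=g_sz_s$. Apply ($*$) to the pair $(y_0,\tilde z)$, which gives one time $s_0$ for the block.

Each of the following kinds of times has expected proportion less than $\eta$: times within $T$ of $0$ or $t_k$; times that are not close; close times with $|s-s_0|<T$; and, by \eqref{eq: forward}, close times with $s+T\le s_0$. At all other times $g_s^{-1}g_{s-T}$ lies in a set of $CT$ elements determined by $y_s$. So the average over $s$ of $H(g_s^{-1}g_{s-T}\,|\,y_s)$ is at most
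\[
\log(2CT)+4\eta T\log|\Phi|<T/4 .
\]
The state $y_{s-T}$ is determined by $y_s$ and $g_s^{-1}g_{s-T}$. The chain rule along a suitable residue class modulo $T$ now gives $H(g_{t_k}\,|\,y_{t_k})\le t_k/4+O(T)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: fibres}]
Fix an integer $J\ge4\log|\Phi|$, and let $S$ be given by Lemma \ref{lem: memory} for $D=16J$. We may assume that $1\in\hull(z)$ for all $z\in S$, since other points are never states. Fix a large $t$.

\emph{Step 1. In any tree, a uniform branch has its first state in $S$ at a time in $(t,2t]$ with probability at most $1/16$.}
Otherwise this happens in an interval $(t',t'+\lceil t/J\rceil]$, $t'\ge t$, with probability at least $1/D$. Condition on that event and stop at time $t'$. This is a $D$-walk avoiding $S$. It has $H(g_{t'})\ge t'-\log D$. Moreover $H(y_{t'})\le t/4+o(t)$, because $y_{t'}$ is at most $\lceil t/J\rceil$ steps from $S$. For large $t$ this contradicts Lemma \ref{lem: memory}.

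\emph{Step 2. Marked vertices.}
Let $\ell$ be large. A vertex $v$ of a tree with root state $y$ is \emph{marked by $\tilde z\in Y$} if $g_v^{-1}\tilde z\in S$ and $\hull(y)\cap\hull(\tilde z)$ has diameter at least $\ell$. This notion is compatible with passing to subtrees. Compactness of the space of trees has two consequences.
\begin{enumerate}[label=(\alph*)]
\item Every vertex whose state lies in a certain neighbourhood of $S$ is marked. Indeed, a tree whose root state is close to $z\in S$ agrees, up to depth $\ell$, with a tree whose root state is $z$.
\item Suppose that a vertex of depth at most $2t$ is marked by $\tilde z$. Then $\tilde z$ lies in a finite set $\tilde S$ that does not depend on the tree or on $\ell$. The two hulls share a point far from $1$, so $K_y$ is close to $K_{\tilde z}$, and $y$ is as close to $\tilde z$ as we like if $\ell$ is large. Hence $\tilde z$ is the only point that marks vertices of depth at most $2t$. Also, up to that depth, the tree agrees with a tree of root state $\tilde z$. The marked vertices are those whose state in the latter tree lies in $S$.
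\end{enumerate}
By (b) and Step 1, a uniform branch meets its first marked vertex at a time in $(t,2t]$ with probability at most $1/16$.

\emph{Step 3. Marked vertices cannot be avoided.}
Call a vertex \emph{safe} if a uniform branch starting there meets a marked vertex within $t$ steps with probability at most $1/4$. By Step 2, at least half of the branches of length $t$ from a safe vertex meet no marked vertex and end at a safe vertex.

Suppose that a safe vertex exists. Starting there, repeatedly choose one of these branches uniformly. Average the shifts of the resulting sequence of subtrees and branches, and take a weak limit. We obtain a stationary sequence of $2$-walks of length $t$, whose states avoid $S$ by (a). Given the initial tree, any $m$ consecutive choices have probability at most $2^{m(1-t)}$. By \eqref{eq: information}, applied to the path $(g_{mt})_{m\in\ZZ}$, and by Lemma \ref{lem: memory},
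\[
m(t-1)-o(m)\le H(g_{mt}\,|\,y_{mt})\le mH(g_t\,|\,y_t)\le mt/2 .
\]
This is absurd, so no vertex is safe.

Consequently every tree has an infinite branch on which marked vertices occur with gaps of at most $t+1$, starting within depth $t$. By (b) they are all marked by the same $\tilde z\in\tilde S$. Then $\hull(y)\cap\hull(\tilde z)$ is infinite, and so $y=\tilde z\in\tilde S$.
\end{proof}

\section{Proof of the main theorem}

From now on we assume that $\Confdim\Xi=n$. Let $k_i$ be as in Lemma \ref{lem: levels}, and put $s_i=2^{-k_i}$. We pass to subsequences freely.

\subsection{The first function and the plan}

\begin{definition}
A function $f$ on an open set $\Omega\subseteq\Xi$ has \emph{finite energy} if it is the locally uniform limit on $\Omega$ of continuous functions $f_i:\Xi\to\RR$ with $e_{s_i}(f_i)(K)\le C_K\kappa(k_i)$ for every compact $K\subseteq\Omega$.
\end{definition}

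By \eqref{eq: chain}, translates of such a function have finite energy.

\begin{lemma}\label{lem: first function}
There is a non-constant controlled function $f$ of finite energy, defined on $\Xi$ or on the complement of a point.
\end{lemma}

\begin{proof}
Choose balls $B_i=B(x_i,r_i)$ and functions that realize $\kappa(k_i)$ up to a factor $2$. Let $v_i$ be their straightenings, and put
\[
\mu_i=2^{N+1}e_{s_ir_i}(v_i)/\kappa(k_i).
\]
By Lemma \ref{lem: straight}(1), $\mu_i[B_i]$ is bounded. Let $R_i\to\infty$ so slowly that $\kappa(k_i)\le2\kappa(k_i-j)$ whenever $2^j\le R_i$. Rounding radii up to dyadic numbers, we see from Lemma \ref{lem: straight}(2) that Lemma \ref{lem: compactness} applies. So $f_i=v_i\circ g_i^{-1}$ converges to a controlled function $f$. It is not constant, because $v_i$ takes the values $0$ and $1$ within distance $2r_i$ of $x_i$. By \eqref{eq: zoom} and \eqref{eq: chain},
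\[
e_{s_i}(f_i)(K)\le C_K\,e_{s_ir_i}(v_i)[B_i]\le C_K\kappa(k_i).\qedhere
\]
\end{proof}

Everything else is built from this function $f$. In Subsection \ref{pole} we combine two of its translates into a function on all of $\Xi$. In Subsection \ref{coordinates} we assemble $n$ translates of the new function into a map to $\RR^n$. In Subsection \ref{flatten} we blow this map up and find a quasisymmetric chart, and in Subsection \ref{end} we conclude.

\subsection{How to get rid of a pole}\label{pole}

\begin{lemma}\label{lem: global}
There is a non-constant function $h:\Xi\to\RR$ of finite energy which, away from at most two points, is a Lipschitz function of two translates of $f$.
\end{lemma}

\begin{proof}
We may assume that $f$ has a pole $p$. Let $\mu$ control $f$. The group $\Stab(p)$ is elementary, so its limit set has at most two points. No finite set separates $\Xi$. Hence there is an open set $W$ on which $f$ is not locally constant, and whose closure avoids $p$ and this limit set.

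Consider the balls $B(x,r)$ with $r\le1/i$ and $\dist(x,\Xi-W)\ge\sqrt r$. For large $i$, the supremum of $\osc(f,B)^n/\mu[B]$ over these balls is finite and positive. Let $B_i=B(x_i,r_i)$ realize at least half of it, and put $R_i=\frac12r_i^{-1/2}$. Every ball $B\subseteq B(x_i,R_ir_i)$ of radius at most $r_i/4$ is in the same family. So Lemma \ref{lem: compactness} applies to
\[
u_i=\frac{f-f(x_i)}{\osc(f,B_i)},\qquad \mu_i=\frac{2\mu}{\mu[B_i]} .
\]
The limit is non-constant on a connected set, so it takes distinct values at some three points. For large $i$, the translate $f\circ g_i^{-1}$ also takes distinct values at these points. Its pole is $g_ip$. These poles take infinitely many values, since the elements $g_i^{-1}$ accumulate only on $\overline W$, which misses the limit set of $\Stab(p)$.

We thus have translates $f',f''$, with poles $p'\ne p''$, that are both injective on the same three points. At one of these points, $z$, we have $f'(z)\ne f'(p'')$ and $f''(z)\ne f''(p')$. For small $\eta>0$ the function
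\[
h=\max\Bigl\{0,\ \min\bigl\{|f'-f'(p'')|,\ |f''-f''(p')|\bigr\}-\eta\Bigr\}
\]
is positive at $z$ and vanishes near $p'$ and $p''$. Substitute the approximations of $f'$ and $f''$ in this formula, keeping the constants. The resulting functions eventually vanish on fixed neighbourhoods of both poles. They show that $h$ has finite energy on all of $\Xi$.
\end{proof}

\subsection{How to find $n$ coordinates}\label{coordinates}

We write $|E|$ for the Lebesgue measure of $E\subseteq\RR^n$.

\begin{lemma}\label{lem: coordinates}
There is a map $F:\Xi\to\RR^n$, whose coordinates are translates of $h$, with $|F(\Xi)|>0$.
\end{lemma}

\begin{proof}
Let $\Theta:\Xi\to\RR^G$ be the map $z\mapsto(h(gz))_{g\in G}$. Let $\Xi\to Y\to\Theta(\Xi)$ be its monotone-light factorization. The first map is equivariant and has connected fibres $K_y$. By Proposition \ref{prop: fibres}, only countably many fibres are non-degenerate, and only finitely many hulls contain $1$. So if $K_y$ is non-degenerate, $\Stab(y)$ has finitely many orbits in $\hull(y)$. It is therefore a quasiconvex subgroup with limit set $K_y$. Its index is infinite, because $h$ is not constant. By the assumption on $G$, $\dim K_y<n$.

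For a map of compact metric spaces with only countably many non-degenerate fibres, the dimension of the domain is at most the supremum of the dimensions of the target and of the fibres. This is a special case of Va\u{\i}n\v{s}te\u{\i}n's theorem \cite[\S4.3]{Eng}. Hence $\dim Y\ge n$. Light maps of compacta do not lower dimension, so $\dim\Theta(\Xi)\ge n$. As $\Theta(\Xi)$ is the inverse limit of its projections to finitely many coordinates, one such projection $X\subseteq\RR^m$ has dimension at least $n$.

Suppose that all projections of $X$ to coordinate $n$-planes have measure zero. Then almost every translate of $X$ lies in the set of points with at most $n-1$ rational coordinates. That set has dimension $n-1$, a contradiction.
\end{proof}

For non-degenerate continua put $\rel(A,A')=\dist(A,A')/\min\{\diam A,\diam A'\}$.

\begin{lemma}\label{lem: Loewner}
There is a finite measure $\mu_F$ on $\Xi$ with the following property. If $\rel(A,A')\le t$, and $\varphi\in C_c^1(\RR^n)$ equals $1$ on $F(A)$ and $0$ on $F(A')$, then
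\[
1\le C_t\int_{\RR^n}|\nabla\varphi|^n\,dF_*\mu_F .
\]
\end{lemma}

\begin{proof}
Let $F_i=(F_i^1,\dots,F_i^n)$ be the approximations of $F$, and let $\mu_F$ be a weak limit of $\sum_le_{s_i}(F_i^l)/\kappa(k_i)$. For large $i$ we can straighten $3\varphi\circ F_i-1$ with respect to $A,A'$. Choose $j$ so that $2^{-j}$ is between $1/8$ and $1/4$ of the smaller diameter. A continuum joining $A$ to $A'$ is covered by $C_t$ balls of radius $2^{-j}$. So Lemma \ref{lem: straight} gives
\[
\kappa(k_i-j)\le C_t\,e_{s_i}(\varphi\circ F_i)(\Xi)\le C_t\sum_l\int\bigl(|\nabla\varphi|\circ F+o(1)\bigr)^n\,de_{s_i}(F_i^l),
\]
where the second inequality uses the uniform convergence $F_i\to F$. Divide by $\kappa(k_i)$ and apply Lemma \ref{lem: levels}.
\end{proof}

\subsection{How to flatten the boundary}\label{flatten}

\begin{lemma}\label{lem: blow up}
There are $p\in\Xi$ and a non-constant continuous map $\Psi:\Xi-\{p\}\to\RR^n$ such that for every compact $K\subseteq\Xi-\{p\}$:
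\begin{enumerate}
\item if $A,A'\subseteq K$ and $\rel(A,A')\le t$, then $\dist(\Psi A,\Psi A')\le C_{K,t}\diam\Psi A$;
\item if $m$ disjoint compact subsets of $K$ have images with a common interior point, then $m\le C_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Away from finitely many poles, $F$ is a Lipschitz function of finitely many translates $f^l$ of $f$. Choose a ball $W$ whose closure avoids the poles, with $|F(W)|>0$. Let $\mu$ be the sum of $\mu_F$ and of measures controlling the $f^l$, and let $\nu=F_*\mu$.

\emph{Choice of a point and of scales.} Let $W_M$ be the set of $x\in W$ with $\mu(B(x,r))\le Mr^{Q+1}$ for all $r$. Since $N>Q+1$, such points satisfy $\diam(FB(x,r))^n\le CMr^{Q+1}$ for small $r$. Covering $W_M$ by $Cr^{-Q}$ such balls shows that $|F(W_M)|=0$.

By Lebesgue differentiation, for almost every $y\in\RR^n$ the measures $\nu_\rho(E)=\rho^{-n}\nu(y+\rho E)$ converge, as $\rho\to0$, to a finite multiple of Lebesgue measure. Choose $x\in W-\bigcup_MW_M$ such that $y=F(x)$ has this property. The function $r^{-Q-1}\mu(B(x,r))$ is unbounded. Let $r_i$ realize at least half of its supremum on $[1/i,\infty)$. Then $r_i\to0$, and with $B_i=B(x,r_i)$ and $\rho_i=\mu(B_i)^{1/n}$ we have
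\[
\mu(B(x,Rr_i))\le2R^{Q+1}\rho_i^n\quad\text{for all }R\ge1 .
\]
So $\mu[B_i]\le C\rho_i^n$. By the choice of $y$, also $\rho_i^n\le\nu(F\overline{B_i})\le C(\diam FB_i)^n$.

\emph{The limit.} Apply Lemma \ref{lem: compactness} to the functions $(f^l-f^l(x))/\rho_i$, with $\mu_i$ a constant multiple of $\mu/\rho_i^n$. It follows that a subsequence of
\[
\Psi_i=(F\circ g_i^{-1}-y)/\rho_i
\]
converges locally uniformly on some $\Xi-\{p\}$ to a map $\Psi$. It is not constant, since $\diam FB_i\ge\rho_i/C$. Moreover $\diam(\Psi B)^n\le C_K\mu_\infty[B]$ for small balls $B\subseteq K$, where $\mu_\infty$ is a weak limit of $(g_i)_*(w_{B_i}\mu_i)$. The image of this last measure under $\Psi_i$ is at most $C\nu_{\rho_i}$. Hence $\mu_\infty(\Psi^{-1}V)\le C|V|$ for all Borel sets $V$.

\emph{Proof of (1).} Suppose that $\Psi A\subseteq B(y_0,b)$ and that $\Psi A'$ misses $\overline B(y_0,b')$, where $b'>b$. A smoothed logarithmic cut-off $\varphi$ equals $1$ on the first ball and $0$ outside the second, and has $\int|\nabla\varphi|^n\le C(\log(b'/b))^{1-n}$. For large $i$ the same inclusions hold for $\Psi_i$, and $\rel(g_i^{-1}A,g_i^{-1}A')\le C_Kt$. Apply Lemma \ref{lem: Loewner} to these continua and to $\varphi((\cdot-y)/\rho_i)$. This gives $1\le C_{K,t}\int|\nabla\varphi|^n\,d\nu_{\rho_i}$. Letting $i\to\infty$ and using $n\ge2$, we get $b'/b\le C_{K,t}$.

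\emph{Proof of (2).} Let $E\subseteq K$ be compact. Cover it by the balls $B(z,s)$, $z\in N_s$, that meet it. The sum of their weights is uniformly bounded, and tends to $0$ outside $E$ as $s\to0$. Therefore $|\Psi E|\le C_K\mu_\infty(E)$. If the images of $m$ disjoint compact subsets of $K$ contain a closed ball $V$, then $m|V|\le C_K\mu_\infty(\Psi^{-1}V)\le C_K|V|$.
\end{proof}

\begin{lemma}\label{lem: chart}
The map $\Psi$ restricts to a quasisymmetric homeomorphism from a non-empty open subset of $\Xi$ onto an open subset of $\RR^n$.
\end{lemma}

\begin{proof}
\emph{Step 1. $\Psi$ is light.} If $\Psi$ had the constant value $y$ on a non-degenerate continuum, then by Lemma \ref{lem: blow up}(1) every non-degenerate continuum in $\Xi-\{p\}$ would meet $\Psi^{-1}(y)$. Then $\Psi$ would be constant.

\emph{Step 2. $\Psi$ is a homeomorphism somewhere.} We follow \cite[\S3]{BK}. A value $y$ is \emph{stable} on a compact set $U$ if every continuous map $U\to\RR^n$ sufficiently close to $\Psi$ takes the value $y$. These values form an open set. A point $z$ is \emph{stable} if $\Psi(z)$ is stable on every compact neighbourhood of $z$.

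If $y$ is stable on $U$, then $U$ contains a stable point over $y$. Otherwise the totally disconnected set $U\cap\Psi^{-1}(y)$ is covered by the interiors of finitely many disjoint compact sets on which $y$ is unstable. Using cut-off functions, we could then combine perturbations on these sets into a perturbation on $U$ that misses $y$.

Finitely many translates of any closed ball cover $\Xi$, so every closed ball has dimension $n$. A light map from a compactum of dimension $n$ to $\RR^n$ has a stable value \cite[\S3]{BK}. Hence stable points are dense.

Fix an open set $U$ whose closure avoids $p$. By Lemma \ref{lem: blow up}(2), the number of stable points of $U$ over a single value has a finite maximum $m$. Choose $m$ such points, with disjoint compact neighbourhoods $U_1,\dots,U_m\subseteq U$. Let $V$ be the open set of values that are stable on every $U_j$. By maximality, over each $y\in V$ there is exactly one stable point in each $U_j$, and no other in $U$. Let $\sigma(y)$ be the one in $U_1$. Since $\sigma(y)$ is stable, nearby values have stable points near $\sigma(y)$, so $\sigma$ is continuous.

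On the non-empty open set $W=\interior U_1\cap\Psi^{-1}V$, the map $\sigma\circ\Psi$ fixes all stable points, so it is the identity. Thus $\Psi$ maps $W$ homeomorphically onto the open set $\sigma^{-1}(\interior U_1)$.

\emph{Step 3. Quasisymmetry.} Choose a closed Euclidean ball $E\subseteq\Psi(W)$ and a much smaller concentric open ball $E'$. Let $x,z,z'\in\sigma(E')$ satisfy $0<d(x,z')\le d(x,z)$. Let $A$ be the image under $\sigma$ of the segment $[\Psi x,\Psi z]$. Let $A'$ be the image of the segment from $\Psi z'$ to $\partial E$ that points directly away from $\Psi x$. If $E'$ is small enough, both continua have diameter at least $d(x,z)$, so $\rel(A,A')\le1$. Lemma \ref{lem: blow up}(1) gives
\[
|\Psi z'-\Psi x|-|\Psi z-\Psi x|\le\dist(\Psi A,\Psi A')\le C|\Psi z-\Psi x| .
\]
So $\Psi$ is weakly quasisymmetric on the connected doubling space $\sigma(E')$. It is therefore quasisymmetric there \cite[Theorem 10.19]{Hei}.
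\end{proof}

\subsection{Proof of Theorem \ref{main thm} and Corollary \ref{main cor}}\label{end}

Suppose that $\Confdim\Xi=n$. Let $B_i$ be balls that shrink to a common centre $x$ in the open set of Lemma \ref{lem: chart}, and let $g_i$ be their zooms. The maps
\[
\frac{\Psi\circ g_i^{-1}-\Psi(x)}{\diam\Psi B_i}
\]
are uniformly quasi-M\"obius homeomorphisms. Along a subsequence, their domains exhaust the complement of a point in $\Xi$ and their images exhaust $\RR^n$. By \eqref{eq: zoom} and quasisymmetry, they and their inverses are bounded and equicontinuous on compact sets. A limit extends to a quasi-M\"obius homeomorphism $\Xi\to\Sph^n$.

So $G$ acts on $\Sph^n$ by uniformly quasiconformal maps, properly and cocompactly on distinct triples. By the theorems of Sullivan and Tukia \cite{Sul,Tuk}, this action is conjugate to a M\"obius action. The latter extends to a geometric action on $\HH^{n+1}$. This proves Theorem \ref{main thm}.

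For the corollary, let $\Lambda$ be the limit set of a quasiconvex subgroup of infinite index, and suppose that $\dim\Lambda=n$. Then $\check H^n(\Lambda;\ZZ)\ne0$ by \cite{BM}. Since $\Lambda\ne\partial G$, it has $m$ disjoint translates for every $m$. Since $\dim\partial G=n$, restriction maps $\check H^n(\partial G;\ZZ)$ onto $\check H^n(\Lambda;\ZZ)^m$. So $\check H^n(\partial G;\ZZ)$ is not finitely generated.

The spaces in item (1) are inverse limits of closed connected $n$-manifolds under maps that collapse connected summands, so their top \v Cech cohomology is cyclic. In item (2), the boundary has the \v Cech cohomology and the dimension of $\Sph^n$ by \cite{BM}, and $G$ is torsion-free. Both items now follow from Theorem \ref{main thm}. \qed

\end{document}
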